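\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\sph{\mathbb{S}^{d-1}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\HH{\mathcal{H}}
\def\CS{\mathcal{S}}
\def\f{\frac}
\def\ve{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Extremal spherical harmonics]{Extremizers of the reverse H\"older inequality for spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{spherical harmonics, extremizers, stability, Strichartz inequalities, uncertainty principles}
\subjclass{33C55, 41A44, 42B10, 42C10}

\begin{abstract}
Let $d\ge3$ and $0<p<2$. For all sufficiently large $n$ we solve the extremal problem
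$$\sup\bigl\{\|Y\|_{L^2(\sph)}/\|Y\|_{L^p(\sph)}:\ Y\text{ a spherical harmonic of degree }n\bigr\}.$$
The supremum is attained exactly at the multiples of rotations of $\Re(x_1+ix_2)^n$, so it is an explicit quotient of Gamma functions. The extremizers are stable, uniformly in $n$, and the result persists when $L^2$ is replaced by $L^q$ with $q$ slightly larger than $2$. The main tool is a new sharp inequality in Euclidean space, a reverse Strichartz inequality whose only extremizers are Gaussians. It holds in every dimension and for every $p<2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 3$, let $\sigma$ be the rotation invariant probability measure on the unit sphere $\sph\subset\RR^d$, and write $\|\cdot\|_p$ for the (quasi-)norm of $L^p(\sigma)$. We denote by $\HH_n^d$ the space of real spherical harmonics of degree $n$, and we put $m=d-2$. This paper concerns the numbers
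$$C_{n,d}(p,q)=\sup_{0\ne Y\in\HH_n^d}\f{\|Y\|_q}{\|Y\|_p},\qquad 0<p<q\le\infty,$$
and the harmonics at which they are attained.

The growth of these numbers is well understood. Sogge \cite{So1} found it for $p=2$. For $(p,q)=(1,2)$ it is given by the $L^1$ lower bound of Sogge and Zelditch \cite{SZ}. Following work of De Carli and Grafakos \cite{DG} on a special basis of $\HH_n^d$, Dai, Feng and Tikhonov \cite{DFT} determined the order for most pairs $(p,q)$. In particular, they proved that
\begin{equation}\label{order}
c\,n^{\f m2(\f1p-\f1q)}\le C_{n,d}(p,q)\le C\,n^{\f m2(\f1p-\f1q)},\qquad 0<p<2\le q\le 2+\f4m .
\end{equation}

Much less is known about the extremal problem itself, although the exact value matters: for instance, $C_{n,d}(p,p')$ is a factor of the best constant in the Pitt inequality of \cite{DGT}. If $q=\infty$ and $p\ge1$, averaging over rotations shows that a zonal harmonic is extremal. Stanton and Weinstein \cite{SW} (see also \cite{Lu}) proved that on $\mathbb S^2$ the highest weight harmonic is a \emph{local} maximizer of $\|Y\|_4/\|Y\|_2$. Upper bounds independent of $d$ were found by Duoandikoetxea \cite{Duo}. For $p<2$ and finite $q$, as far as we know, not even the leading coefficient in \eqref{order} has been determined.

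Let $S_n(x)=\Re(x_1+ix_2)^n$, and let
$$\CS_n=\{\Re(\omega\cdot x)^n:\ \omega\in\CC^d,\ \omega\cdot\omega=0\}\subset\HH_n^d$$
be the closed cone of \emph{sectoral harmonics}, that is, of multiples of rotations of $S_n$. (The dot product is always bilinear.) For $Y\neq0$ put
$$\delta(Y)=\min_{S\in\CS_n}\f{\|Y-S\|_2}{\|Y\|_2}.$$
Our main result is the following.

\begin{thm}\label{main}
Let $d\ge3$ and $0<p<2$. There exist $n_0$, $c>0$ and $q_0>2$, depending only on $d$ and $p$, such that for all $n\ge n_0$ and $2\le q\le q_0$,
\begin{equation}\label{stab}
\f{\|Y\|_q}{\|Y\|_p}\le\bigl(1-c\,\delta(Y)^2\bigr)\f{\|S_n\|_q}{\|S_n\|_p},\qquad 0\ne Y\in\HH_n^d .
\end{equation}
In particular, $C_{n,d}(p,q)=\|S_n\|_q/\|S_n\|_p$, and the extremizers are precisely the nonzero sectoral harmonics.
\end{thm}

The constant is explicit, because
$$\|S_n\|_p^p=\gamma_p\,\f{\Gamma(\f d2)\Gamma(\f{np}2+1)}{\Gamma(\f{np+d}2)},\qquad
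\gamma_p:=\f1{2\pi}\int_0^{2\pi}|\cos t|^p\,dt=\f{\Gamma(\f{p+1}2)}{\sqrt\pi\,\Gamma(\f p2+1)}.$$
The case $(p,q)=(1,2)$ is the exact form of the Sogge--Zelditch inequality on the sphere.

\begin{cor}\label{cor}
If $n\ge n_0(d)$ and $Y\in\HH_n^d$, then
$$\|Y\|_2\le\f{\pi}{2\sqrt2}\,\f{\Gamma(\f{n+d}2)}{\Gamma(\f n2+1)}\left(\f{n!}{\Gamma(\f d2)\Gamma(n+\f d2)}\right)^{1/2}\|Y\|_1,$$
with equality if and only if $Y$ is sectoral.
\end{cor}

\begin{rem}
For $q=2$ the same constant works for complex harmonics. To see this, apply the real inequality to $\Re(e^{i\theta}Y)$, raise it to the power $p$, average in $\theta$, and use the concavity of $s^{p/2}$. The complex highest weight harmonic $(x_1+ix_2)^n$ is \emph{not} extremal: it loses the factor $\sqrt2\,\gamma_p^{1/p}<1$.
\end{rem}

\begin{rem}
Some bound on $q$ is needed in general. By \cite{DFT}, sectoral harmonics do not even give the right order if $p>1$ and $q>(1+\f2m)p'$. Our $n_0$ and $q_0$ come from a compactness argument and are not effective. We do not know whether sectoral harmonics are extremal for $q=2$ in every degree.
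\end{rem}

\begin{rem}
Near a great circle, harmonics of large degree behave like solutions of the harmonic oscillator equation in $\RR^m$. Theorem~\ref{main} rests on the fact that, for $p<2$, Gaussians \emph{minimize} the space-time $L^p$ norm of such solutions among data of given $L^2$ norm (Theorem~\ref{flat}). This is the counterpart below $L^2$ of the conjecture that Gaussians maximize the Strichartz norm, which Foschi \cite{Fo} and Hundertmark and Zharnitsky \cite{HZ} proved in dimensions one and two. Their proofs need even exponents, whereas ours applies to all $m$ and all $0<p<2$.
\end{rem}

Section 2 contains the Euclidean inequality. Section 3 describes harmonics near a great circle. Theorem~\ref{main} is proved in Section 4, by combining a concentration argument with a local analysis, in the manner of Bianchi and Egnell \cite{BE}. Section 5 gives three applications.

\section{A reverse Strichartz inequality}

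In this section $m\ge1$ is arbitrary, functions are complex-valued, and norms refer to Lebesgue measure. Throughout the paper $\int_\TT\dots dt$ denotes the \emph{mean value} over $\TT=\RR/2\pi\mathbb Z$.

Let $h_0(\xi)=\pi^{-m/4}e^{-|\xi|^2/2}$, and let $h_\alpha=(2^{|\alpha|}\alpha!)^{-1/2}H_\alpha h_0$ be the orthonormal Hermite functions on $\RR^m$, where $H_\alpha(\xi)=(2\xi)^\alpha+\text{lower order terms}$. Put $E_j=\operatorname{span}\{h_\alpha:|\alpha|=j\}$. If $f=\sum_j f_j$ with $f_j\in E_j$, set
$$U_tf=\sum_{j\ge0}e^{ijt}f_j .$$
This is the unitary group of the harmonic oscillator, also called the fractional Fourier transform.

\begin{thm}\label{flat}
Let $0<p<2$ and $f\in L^2(\RR^m)$, and assume that $\log^+\|U_tf\|_p$ is integrable on $\TT$. Then
\begin{equation}\label{geo}
\exp\int_\TT\log\|U_tf\|_p\,dt\ \ge\ \|h_0\|_p\,\|f\|_2 .
\end{equation}
Consequently, for every $f\in L^2(\RR^m)$,
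\begin{equation}\label{ari}
\int_\TT\|U_tf\|_p^p\,dt\ \ge\ \|h_0\|_p^p\,\|f\|_2^p .
\end{equation}
In either inequality, equality holds if and only if $f(\xi)=a\,e^{-|\xi|^2/2+b\cdot\xi}$ with $a\in\CC$ and $b\in\CC^m$.
\end{thm}

We shall use two classical results.

\begin{lem}\label{known}
\begin{enumerate}[\rm (i)]
\item {\rm(Beckner \cite{Be})} For $1<p<2$, the norm of the Fourier transform from $L^p(\RR^m)$ to $L^{p'}(\RR^m)$ is attained at every Gaussian $e^{-a|\xi-\xi_0|^2}$, $a>0$.
\item {\rm(Janson \cite{Ja}, Carlen \cite{Ca})} If $F$ is entire on $\CC^m$, $V_0(\zeta)=e^{-|\zeta|^2/4}$ and $0<s\le2$, then $\|FV_0\|_2/\|V_0\|_2\le\|FV_0\|_s/\|V_0\|_s$.
\end{enumerate}
\end{lem}

The idea is to bound the Bargmann transform of $f$ at a point of phase space by a geometric mean along the classical orbit of that point. The argument is in the spirit of complex interpolation for families of spaces \cite{CCRSW}. The application of Beckner's theorem to a windowed Fourier transform goes back to Lieb \cite{Li}, and the mixed norm estimate below is of Littlewood's type (see \cite{Fou}).

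Put $r=\min(p,1)$ and $\bar p=\max(p,1)$. For $u\in L^2(\RR^m)$ and $x,y\in\RR^m$ define
$$G[u](x,y)=\begin{cases}|u(x)|,&0<p\le1,\\[1mm]
\displaystyle\Bigl|\int_{\RR^m}u(\xi)\,e^{-\f{p'-1}2|\xi-x|^2+iy\cdot\xi}\,d\xi\Bigr|,&1<p<2.\end{cases}$$
For $\zeta\in\CC^m$ define $x_t,y_t\in\RR^m$ by $x_t+iy_t=e^{-it}\zeta$. Finally, for $f=\sum c_\alpha h_\alpha$ let
$$F(\zeta)=\sum_\alpha\f{c_\alpha\zeta^\alpha}{\sqrt{2^{|\alpha|}\alpha!}},\qquad V(\zeta)=|F(\zeta)|e^{-|\zeta|^2/4}.$$
Then $F$ is entire and $\|V\|_2=(2\pi)^{m/2}\|f\|_2$. The constants $C_1,C_2,C_3$ below depend only on $m$ and $p$.

\begin{lem}\label{jensen}
There is $C_1$ such that, for every $f\in L^2$ and almost every $\zeta$,
$$V(\zeta)\le C_1\exp\int_\TT\log G[U_tf](x_t,y_t)\,dt,$$
with equality when $f=h_0$.
\end{lem}

\begin{proof}
Write $w=e^{it}$ and, with $1/\bar p'=1-1/\bar p$,
$$\eta_t=\f{x_t}{\bar p}+\f{iy_t}{\bar p'}=\f{\zeta}{2w}+\Bigl(\f1{\bar p}-\f12\Bigr)\bar\zeta w .$$
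If $p\le1$, let $\Phi_\zeta(t)=(U_tf/h_0)(\eta_t)$; in this case $\eta_t=x_t$ is real. If $p>1$, let
$$\Phi_\zeta(t)=\Bigl(\f{p'}{2\pi}\Bigr)^{m/2}\int_{\RR^m}\f{U_tf(\xi)}{h_0(\xi)}\,e^{-\f{p'}2(\xi-\eta_t)\cdot(\xi-\eta_t)}\,d\xi .$$
Expanding the square, we find in both cases that
\begin{equation}\label{modulus}
|\Phi_\zeta(t)|=C_1\,G[U_tf](x_t,y_t)\exp\Bigl(\f{|x_t|^2}{2\bar p}+\f{|y_t|^2}{2\bar p'}\Bigr).
\end{equation}

Suppose that $f=h_\alpha$. Gaussian averaging does not change the leading term of a polynomial. Hence $\Phi_\zeta(t)=w^{|\alpha|}P(\eta_t)$, where $P(\eta)$ equals $(2^{|\alpha|}\alpha!)^{-1/2}(2\eta)^\alpha$ plus terms of lower degree. So $\Phi_\zeta$ is a polynomial in $w$ with constant term $F(\zeta)$. By linearity this holds for all finite Hermite sums.

By \eqref{modulus}, the linear map $f\mapsto\Phi$ is continuous from $L^2(\RR^m)$ to $L^2_{\rm loc}(\CC^m\times\TT)$. Therefore, for any $f\in L^2$ and almost every $\zeta$, the function $\Phi_\zeta$ belongs to the Hardy space $H^2(\TT)$ and has mean $F(\zeta)$. Jensen's inequality gives
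$$\log|F(\zeta)|\le\int_\TT\log|\Phi_\zeta(t)|\,dt .$$
The mean value of the exponent in \eqref{modulus} is $|\zeta|^2/4$, and the stated inequality follows. If $f=h_0$, then $\Phi_\zeta\equiv1$ and equality holds.
\end{proof}

Taking $f=h_0$ in \eqref{modulus}, we also obtain
\begin{equation}\label{Gh}
G[h_0](x,y)=C_1^{-1}\exp\Bigl(-\f{|x|^2}{2\bar p}-\f{|y|^2}{2\bar p'}\Bigr).
\end{equation}
We say that a function of $(x,y)$ \emph{splits} if it agrees almost everywhere with a function of $x$ times a function of $y$.

\begin{lem}\label{bilinear}
There is $C_2$ such that, for all $u,v\in L^2\cap L^p$,
$$\iint\bigl(G[u](x,y)\,G[v](y,-x)\bigr)^r\,dx\,dy\le C_2\|u\|_p^r\|v\|_p^r,$$
with equality when $u=v=h_0$. If equality holds and $u,v\ne0$, then $G[v]$ splits.
\end{lem}

\begin{proof}
For $p\le1$ this is an identity with $C_2=1$, and $G[v]$ always splits. Let $p>1$, and put
$$N(u)=\Bigl(\int\|G[u](x,\cdot)\|_{p'}^p\,dx\Bigr)^{1/p}.$$
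Apply Lemma~\ref{known}(i) for each $x$ and integrate in $x$. This gives $N(u)\le C_2^{1/2}\|u\|_p$, with a constant for which $u=h_0$ gives equality. By H\"older's inequality in $y$ and then in $x$, the integral in the lemma is at most
$$N(u)\,\Bigl\|\,\|G[v](y,-x)\|_{L^p_y}\Bigr\|_{L^{p'}_x}\le N(u)N(v).$$
The last step is Minkowski's integral inequality with exponent $p'/p\in(1,\infty)$. It is an equality exactly when $G[v]$ splits. By \eqref{Gh}, both applications of H\"older's inequality are also equalities when $u=v=h_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $f\ne0$, and let $a_t\ge\|U_tf\|_p$ be any function with integrable logarithm. Put
$$g_t(\zeta)=\left(\f{G[U_tf](x_t,y_t)\;G[U_{t+\pi/2}f](y_t,-x_t)}{a_t\,a_{t+\pi/2}}\right)^r .$$
Note that $(x_{t+\pi/2},y_{t+\pi/2})=(y_t,-x_t)$. Lemma~\ref{jensen} and the inequality of the means therefore give, for almost every $\zeta$,
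\begin{equation}\label{amgm}
V(\zeta)^{2r}\le M^{2r}\exp\int_\TT\log g_t(\zeta)\,dt\le M^{2r}\int_\TT g_t(\zeta)\,dt,
\end{equation}
where $M=C_1\exp\int_\TT\log a_t\,dt$. The map $\zeta\mapsto(x_t,y_t)$ preserves Lebesgue measure, so $\int g_t\,d\zeta\le C_2$ by Lemma~\ref{bilinear}. Thus $\|V\|_{2r}\le C_2^{1/(2r)}M$, and Lemma~\ref{known}(ii) yields
$$\|f\|_2\le C_3\exp\int_\TT\log a_t\,dt .$$
For $f=h_0$ and $a_t=\|h_0\|_p$ every step is an equality, since by \eqref{Gh} the function $g_t(\zeta)$ does not depend on $t$. Hence $C_3=1/\|h_0\|_p$. Taking $a_t=\|U_tf\|_p+\ve$ and letting $\ve\to0$ proves \eqref{geo}. The inequality of the means then gives \eqref{ari}, and equality in \eqref{ari} forces equality in \eqref{geo}.

Suppose that equality holds in \eqref{geo}. We may then take $a_t=\|U_tf\|_p$, and all the steps above are equalities. By Lemma~\ref{bilinear}, $G[U_tf]$ splits for almost every $t$. By equality in \eqref{amgm}, $V^{2r}=M^{2r}g_t$ for almost every $(t,\zeta)$. So for almost every $t$ the continuous function $V(e^{it}(x+iy))$ splits.

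On a small ball where $F\ne0$, write $F=e^\psi$ with $\psi$ holomorphic. The mixed derivatives $\partial_{x_j}\partial_{y_k}$ of $\Re\psi(e^{it}(x+iy))$ vanish, that is, $\Im(e^{2it}\partial_j\partial_k\psi)=0$. As this holds for almost every $t$, the function $\psi$ is affine. Hence $F$ is a multiple of $e^{b\cdot\zeta/2}$ for some $b\in\CC^m$. By the generating function of the Hermite polynomials, $f$ is then a multiple of $f^b(\xi)=e^{-|\xi|^2/2+b\cdot\xi-b\cdot b/4}$, and
\begin{equation}\label{coh}
U_tf^b(\xi)=\exp\bigl(-\tfrac12|\xi|^2+e^{it}b\cdot\xi-\tfrac14e^{2it}b\cdot b\bigr).
\end{equation}
Conversely, $|U_tf^b|$ is a translate of $\|f^b\|_2h_0$, so $f^b$ gives equality in \eqref{geo} and \eqref{ari}.
\end{proof}

\section{Spherical harmonics near a great circle}

On $\sph$ we use the coordinates $t\in\TT$ and $\xi\in\RR^m$, $|\xi|<\sqrt n$, defined by
$$x_1+ix_2=\sqrt{1-|\xi|^2/n}\;e^{it},\qquad(x_3,\dots,x_d)=\xi/\sqrt n .$$
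The measure $d\mu=dt\,d\xi$ equals $c_d\,n^{m/2}d\sigma$. \emph{In Sections 3 and 4 all norms on the sphere are taken with respect to $\mu$.} This does not affect \eqref{stab}. For a two-dimensional subspace $\Pi\subset\RR^d$ let
$$T_R(\Pi)=\{x\in\sph:\dist(x,\Pi)\le R/\sqrt n\}.$$
For the $(x_1,x_2)$-plane this is $T_R=\TT\times B_R$, where $B_R=\{|\xi|\le R\}$.

For $0\le j\le n$ let $E_{n,j}\subset L^2(\RR^m)$ consist of the functions $(1-|\xi|^2/n)^{(n-j)/2}P(\xi)$ on $B_{\sqrt n}$, extended by zero, where $P$ is a complex polynomial of degree at most $j$ that is orthogonal to all polynomials of degree less than $j$ for the weight $(1-|\xi|^2/n)^{n-j}$. The spherical polynomials of degree at most $n$ with frequency $-k\le0$ in $t$ are the functions $(x_1-ix_2)^kP(\xi)$ with $\deg P\le n-k$. Since $\HH_n^d$ is the orthogonal complement of the polynomials of lower degree, it consists of the functions
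\begin{equation}\label{expand}
Y=\sqrt2\,\Re\Bigl(e^{-int}\sum_{j=0}^{n-1}e^{ijt}\phi_j(\xi)\Bigr)+\phi_n(\xi),\qquad\phi_j\in E_{n,j},\quad\phi_n\text{ real}.
\end{equation}
We call $\phi_j$ the \emph{components} of $Y$. Note that $\int_\TT Y^2dt=\sum_j|\phi_j|^2$.

\begin{lem}\label{modes}
\begin{enumerate}[\rm (i)]
\item For fixed $j$, the spaces $E_{n,j}$ have orthonormal bases $\{h_{n,\alpha}\}_{|\alpha|=j}$ such that $h_{n,\alpha}\to h_\alpha$ locally uniformly, and $|h_{n,\alpha}(\xi)|\le C_je^{-|\xi|^2/8}$ for large $n$.
\item For all $R\ge1$ and $\ve>0$ there is $J$ such that $\|\phi\|_{L^2(B_R)}\le\ve\|\phi\|_2$ whenever $\phi\in E_{n,j}$ and $J<j\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The weights converge locally uniformly to $e^{-|\xi|^2}$, and they are at most $e^{-|\xi|^2/2}$ if $n\ge2j$. So their moments converge, and it suffices to apply the Gram--Schmidt process to the monomials, ordered by degree.

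(ii) Let $\|\phi\|_2=1$ and $k=n-j$. The function $e^{-ikt}\phi$ is an eigenfunction of the spherical Laplacian with eigenvalue $-n(n+m)$. In our coordinates this reads
\begin{equation}\label{pde}
\Delta\phi-\tfrac1n\operatorname{div}\bigl(\xi\,(\xi\cdot\nabla\phi)\bigr)-Q\phi+\Lambda\phi=0,\qquad Q=\f{k^2}{n^2}\,\f{|\xi|^2}{1-|\xi|^2/n},
\end{equation}
where $\Lambda=m+2j-j^2/n$. Thus $j\le\Lambda\le(m+2)n$. The corresponding energy identity is
$$\int\bigl(|\nabla\phi|^2-\tfrac1n|\xi\cdot\nabla\phi|^2+Q|\phi|^2\bigr)d\xi=\Lambda .$$
Let $\rho\ge R$ and $j\ge18\rho^2$. On $B_{3\rho}$ we have $|\xi|^2\le n/2$, so $\|\nabla\phi\|_{L^2(B_{3\rho})}^2\le2\Lambda$. Moreover, \eqref{pde} is uniformly elliptic there, and interior regularity gives $\|\phi\|_{H^2(B_{2\rho})}\le C_\rho\Lambda$. Since $\Lambda/n$ is bounded, \eqref{pde} now shows that $\|(\Delta+\Lambda)\phi\|_{L^2(B_{2\rho})}\le C_\rho$. Let $v=\chi(\cdot/\rho)\phi$, where $\chi$ is a fixed smooth function with $1_{B_1}\le\chi\le1_{B_2}$. Then
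$$\|v\|_2\le1,\qquad\|(\Delta+\Lambda)v\|_2\le C\rho^{-1}\sqrt\Lambda+C_\rho .$$

Given $\tau>0$, write $v=v_1+v_2$, where $\widehat{v_1}$ is the restriction of $\widehat v$ to the shell $\Omega=\{\eta:||\eta|-\sqrt\Lambda|\le\tau\}$. By Plancherel's theorem, $\|v_2\|_2\le(\tau\sqrt\Lambda)^{-1}\|(\Delta+\Lambda)v\|_2$. To estimate $v_1$, fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $B_1$ and $\operatorname{supp}\widehat\psi\subset B_1$. Every ball of radius $1/R$ meets $\Omega$ in a set of measure at most $C\tau R^{1-m}$. Schur's test on the Fourier side therefore gives $\|\psi(\cdot/R)v_1\|_2\le C\sqrt{R\tau}$. Altogether,
$$\|\phi\|_{L^2(B_R)}\le C\sqrt{R\tau}+\f{C}{\tau\rho}+\f{C_\rho}{\tau\sqrt j}.$$
Choose $\tau$ small, then $\rho$ large, and then $J$ large.
\end{proof}

Consider harmonics $Y_n\in\HH_n^d$ with $\|Y_n\|_2=1$, where $n\to\infty$ along some sequence. By Lemma~\ref{modes}(i) and a diagonal argument, we may pass to a subsequence along which, for every $j$, the $j$-th component of $Y_n$ converges in $L^2$ and locally uniformly to some $f_j\in E_j$. We call $f=\sum f_j$ the \emph{profile} of the subsequence. It satisfies $\|f\|_2\le1$. The profile along a sequence of planes is defined in the same way, after rotating these planes to the $(x_1,x_2)$-plane.

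\begin{lem}\label{profile}
If $(Y_n)$ has profile $f$, then for all $R\ge1$ and $0<s\le2$,
$$\lim_{n\to\infty}\int_{T_R}|Y_n|^s\,d\mu=2^{s/2}\gamma_s\int_\TT\int_{B_R}|U_tf|^s\,d\xi\,dt .$$
\end{lem}

\begin{proof}
The functional $\int_{T_R}|\cdot|^s\,d\mu$ is uniformly continuous on bounded subsets of $L^2(T_R)$. By Lemma~\ref{modes}(ii), we may therefore discard the components with $j>J$ on both sides, at the cost of an arbitrarily small error. What remains of $Y_n$ is $\sqrt2\Re(e^{-int}u)+o(1)$, uniformly on $T_R$, where $u=\sum_{j\le J}e^{ijt}f_j$ is continuous. Averaging over the fast phase $nt$ gives the result.
\end{proof}

We write
$$e_n=S_n/\|S_n\|_2=A_n(\xi)\cos nt,\qquad A_n=\sqrt2\,h_{n,0}.$$
The function $A_n$ is radially decreasing. By Lemma~\ref{modes}(i),
$$\|e_n\|_p^p\longrightarrow\kappa:=2^{p/2}\gamma_p\|h_0\|_p^p .$$

\begin{lem}\label{gauss}
If $(Y_n)$ has profile $f=af^b$ and $\|f\|_2=1$, then $\delta(Y_n)\to0$.
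\end{lem}

\begin{proof}
Let $\tau=b\cdot b/(4n)$ and $\omega=(1-\tau,-i(1+\tau),b/\sqrt n)$. Then $\omega\cdot\omega=0$, so $Z_n=\sqrt2\Re\bigl(a(\omega\cdot x)^n\bigr)$ belongs to $\CS_n$. By \eqref{coh},
$$e^{int}(\omega\cdot x)^n=\Bigl(\sqrt{1-|\xi|^2/n}\,(1-\tau e^{2it})+\tfrac1ne^{it}b\cdot\xi\Bigr)^n\longrightarrow U_tf^b(\xi)$$
locally uniformly. Moreover,
$$\|Z_n\|_2^2=|a|^2\bigl(|\omega|^2/2\bigr)^n\|(x_1-ix_2)^n\|_2^2\longrightarrow|a|^2e^{|b|^2/2}\pi^{m/2}=\|f\|_2^2=1 .$$
Thus the components of $Z_n$ and of $Y_n$ have the same limits $f_j$, and these limits carry all the mass. Hence $\|Y_n-Z_n\|_2\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We need three known results. The first two are stated for the measure $\mu$, which absorbs the powers of $n$.

\begin{lem}\label{tools}
\begin{enumerate}[\rm (i)]
\item {\rm(Sogge \cite{So1})} If $2\le s\le2+\f4m$, then $\|Z\|_s\le C\|Z\|_2$ for all $Z\in\HH_n^d$, with $C$ independent of $n$.
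\item {\rm(\cite[Theorem 1.1]{So2} for $d=3$, \cite[Theorem 1.1]{BS} for $d\ge4$)} There is $s>2$ with the following property. For every $\ve>0$ there is $\eta>0$ such that, for large $n$, every $Z\in\HH_n^d$ with $\|Z\|_2\le1$ and $\sup_\Pi\|Z\|_{L^2(T_1(\Pi))}\le\eta$ satisfies $\|Z\|_s\le\ve$.
\item {\rm(Arestov \cite{Ar})} Let $\varphi$ be smooth on $[0,\infty)$, with $\varphi(v)$ and $v\varphi'(v)$ nondecreasing. Then $\int_\TT\varphi(|T'|/n)\,dt\le\int_\TT\varphi(|T|)\,dt$ for every trigonometric polynomial $T$ of degree at most $n$.
\end{enumerate}
\end{lem}

We first show that almost extremal harmonics are close to sectoral ones.

\begin{prop}\label{global}
Let $0<p<2$. If $Y_n\in\HH_n^d$, $\|Y_n\|_2=1$ and $\limsup\|Y_n\|_p^p\le\kappa$ as $n\to\infty$ along a sequence, then $\delta(Y_n)\to0$.
\end{prop}

\begin{proof}
The hypothesis passes to subsequences, so it is enough to prove the conclusion along a subsequence.

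\smallskip
\emph{Step 1. Boundedly many tubes carry almost all the mass.} Let $0<\ve<1/3$. Choose $a>0$ with $a^{2-p}(\kappa+1)\le\ve^2$, and let $X_n=\{|Y_n|>a\}$. For large $n$,
$$\|Y_n\|_{L^2(\sph\setminus X_n)}\le\ve,\qquad\mu(X_n)\le(\kappa+1)a^{-p}.$$
By H\"older's inequality and Lemma~\ref{tools}(ii), there is $\eta>0$ such that, for large $n$ and $Z\in\HH_n^d$,
\begin{equation}\label{small}
\|Z\|_2\le1,\quad\sup_\Pi\|Z\|_{L^2(T_1(\Pi))}\le\eta\quad\Longrightarrow\quad\|Z\|_{L^2(X_n)}\le\ve .
\end{equation}
Take $J$ from Lemma~\ref{modes}(ii), applied with $R=1$ and $\eta/2$. Let $P_\Pi$ be the orthogonal projection of $\HH_n^d$ that keeps the components with $j\le J$, in coordinates adapted to $\Pi$. If $\|Z\|_2\le1$ and $\|Z\|_{L^2(T_1(\Pi))}>\eta$, then $\|P_\Pi Z\|_2\ge\eta/2$. So replacing $Z$ by $Z-P_\Pi Z$ lowers $\|Z\|_2^2$ by at least $\eta^2/4$.

Start with $Z=Y_n$ and repeat this operation as long as possible. We obtain
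$$Y_n=Z_1+\dots+Z_I+Z,\qquad I\le4/\eta^2,$$
where $Z$ satisfies the hypotheses of \eqref{small}, $\|Z_i\|_2\le1$, and $Z_i$ lies in the range of $P_{\Pi_i}$ for a plane $\Pi_i=\Pi_i(n)$. By Lemma~\ref{modes}(i), there is $R$, independent of $n$, such that the $L^2$ norm of $Z_i$ outside $T_R(\Pi_i)$ is at most $\ve\eta^2/4$. Hence the $L^2$ norm of $Y_n$ outside $\bigcup_iT_R(\Pi_i)$ is at most $3\ve$, and
\begin{equation}\label{mass}
\sum_{i\le I}\int_{T_R(\Pi_i)}Y_n^2\,d\mu\ge1-9\ve^2 .
\end{equation}

\emph{Step 2. Separated planes.} Let $\varrho(\Pi,\Pi')$ be the operator norm of the difference of the orthogonal projections onto $\Pi$ and $\Pi'$. Call two sequences of planes \emph{separated} if $\sqrt n\,\varrho(\Pi,\Pi')\to\infty$. In that case
$$\mu\bigl(T_R(\Pi)\cap T_R(\Pi')\bigr)\to0\quad\text{for every }R .$$
Indeed, some unit vector orthogonal to $\Pi'$ has a projection of length $\varrho(\Pi,\Pi')$ on $\Pi$. So, in coordinates adapted to $\Pi$, the points of the intersection satisfy $\sqrt{n-R^2}\,\varrho(\Pi,\Pi')|\cos(t-t_0)|\le2R$ for some $t_0=t_0(n)$.

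Since $p<2$ and $\|Y_n\|_2=1$, the integral of $|Y_n|^p$ over such an intersection tends to zero. Therefore, if $f^{(1)},\dots,f^{(I)}$ are profiles along pairwise separated planes, then \eqref{ari} and Lemma~\ref{profile}, with $R\to\infty$, give
\begin{equation}\label{budget}
\kappa\sum_i\|f^{(i)}\|_2^p\le2^{p/2}\gamma_p\sum_i\int_\TT\|U_tf^{(i)}\|_p^p\,dt\le\kappa .
\end{equation}
If instead $\sqrt n\,\varrho(\Pi,\Pi')\le C$, then $T_R(\Pi')\subset T_{R+C}(\Pi)$ and vice versa. By Lemma~\ref{profile} with $s=2$, the profiles along $\Pi$ and $\Pi'$ then have the same $L^2$ norm.

\smallskip
\emph{Step 3. A single profile.} Pass to a subsequence along which $I$ is constant and any two of the sequences $\Pi_i$ are either separated or within $O(n^{-1/2})$ of each other. After enlarging $R$ and discarding some planes, we may assume that the planes in \eqref{mass} are pairwise separated and have profiles $f^{(i)}$. Then $\sum\|f^{(i)}\|_2^2\ge1-9\ve^2$ by \eqref{mass}, and $\sum\|f^{(i)}\|_2^p\le1$ by \eqref{budget}. Hence
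\begin{equation}\label{big}
\max_i\|f^{(i)}\|_2^{2-p}\ge1-9\ve^2 .
\end{equation}

Use this once, with a small $\ve$, to fix a subsequence and planes $\Pi$ whose profile $f$ satisfies $\|f\|_2^p>1/2$. For any smaller $\ve$, a further subsequence has planes $\Pi'$ whose profile $f'$ satisfies \eqref{big}, and so $\|f'\|_2^p>1/2$. By \eqref{budget}, $\Pi$ and $\Pi'$ are not separated along any subsequence. Thus $\|f\|_2=\|f'\|_2$. As $\ve$ is arbitrary, $\|f\|_2=1$.

Now \eqref{budget} shows that $f$ gives equality in \eqref{ari}. By Theorem~\ref{flat}, $f$ is a multiple of some $f^b$, and Lemma~\ref{gauss} completes the proof.
\end{proof}

Next we study a neighbourhood of $e_n$ whose size is independent of $n$. A direct Taylor expansion is not available, since $|v|^p$ is singular at $0$ and $e_n$ oscillates rapidly. We write $|v|^p$ as a superposition of smooth functions, for each of which the increment has a sign.

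\begin{prop}\label{local}
Let $0<p<2$ and $0<\theta<1$. There are $\ve_0>0$ and $n_1$ with the following property. If $n\ge n_1$, and $Z\in\HH_n^d$ satisfies $\|Z\|_2\le\ve_0$ and has components $\phi_0=\phi_1=0$, then
$$\|e_n+Z\|_p^p\ge\|e_n\|_p^p\bigl(1+\theta\|Z\|_2^2\bigr).$$
\end{prop}

\begin{proof}
Let $\varphi_s(v)=\log(1+v^2/s^2)$. By scaling, there is $c_p>0$ such that
\begin{equation}\label{super}
|v|^p=c_p\int_0^\infty\varphi_s(v)\,s^{p-1}ds,\qquad v\in\RR .
\end{equation}
For fixed $\xi$, the function $T=e_n+Z$ is a trigonometric polynomial in $t$ with leading term $A\cos nt$, where $A=A_n(\xi)$. Thus $n^{-4k}T^{(4k)}\to A\cos nt$ as $k\to\infty$. Iterating Lemma~\ref{tools}(iii), we get
$$D(s,\xi):=\int_\TT\bigl[\varphi_s(e_n+Z)-\varphi_s(e_n)\bigr]dt\ge0 .$$
So for every $L>1$,
\begin{equation}\label{cut}
\|e_n+Z\|_p^p-\|e_n\|_p^p\ge c_p\int_{1/L}^L\int D(s,\xi)\,d\xi\;s^{p-1}ds .
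\end{equation}

Let $\ell=2+\f1m\in(2,3]$. For $1/L\le s\le L$ the second and third derivatives of $\varphi_s$ are uniformly bounded on $\RR$. Hence
$$\varphi_s(e_n+Z)-\varphi_s(e_n)=\varphi_s'(e_n)Z+\tfrac12\varphi_s''(e_n)Z^2+O_L(|Z|^\ell).$$
The frequencies of $\varphi_s'(A\cos nt)$ are odd multiples of $n$, those of $\varphi_s''(A\cos nt)$ are even multiples of $n$, and $Z$ has degree less than $n$ in $t$. So the linear term has mean zero, and the mean of the quadratic term is the product of the means of its factors. We have $\tfrac12\varphi_s''(v)=\Re(s+iv)^{-2}$. Differentiating the identity $\int_\TT(s+iA\cos t)^{-1}dt=(s^2+A^2)^{-1/2}$ in $s$, we get
$$\int_\TT\tfrac12\varphi_s''(A\cos nt)\,dt=s\,(s^2+A^2)^{-3/2}.$$
Therefore \eqref{cut} and Lemma~\ref{tools}(i) yield
\begin{equation}\label{second}
\|e_n+Z\|_p^p-\|e_n\|_p^p\ge\sum_{j=2}^n\int W_L(A_n)|\phi_j|^2d\xi-C_L\|Z\|_2^\ell,
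\end{equation}
where
$$W_L(A)=c_p\int_{1/L}^Ls^p(s^2+A^2)^{-3/2}ds .$$
The function $W_L$ is bounded, continuous and decreasing on $[0,\infty)$. As $L\to\infty$ it increases to
$$W_\infty(A)=\tfrac12p^2\gamma_pA^{p-2}.$$
To check this formula, put $v=A\cos t$ in \eqref{super} and average in $t$. This gives
$$\gamma_pA^p=2c_p\int_0^\infty\log\f{s+\sqrt{s^2+A^2}}{2s}\;s^{p-1}ds,$$
and it remains to apply $A^{-1}\partial_AA\,\partial_A$ to both sides.

Fix $\theta'\in(\theta,1)$. We claim that, for a suitable $L$ and all large $n$,
\begin{equation}\label{claim}
\int W_L(A_n)|\phi|^2d\xi\ge\theta'\kappa\|\phi\|_2^2,\qquad\phi\in E_{n,j},\quad2\le j\le n .
\end{equation}
Since $\ell>2$ and $\|e_n\|_p^p\to\kappa$, the proposition follows from \eqref{second} and \eqref{claim}. To prove the claim, choose $R\ge1$ so that $W_\infty(\sqrt2h_0(\xi))>2\kappa$ for $|\xi|=R$. Take $J$ from Lemma~\ref{modes}(ii), applied with this $R$ and $\ve=2^{-1/2}$.

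\smallskip
\emph{Case 1: $j>J$.} If $L$ and then $n$ are large, $W_L(A_n)\ge2\kappa$ outside $B_R$. At least half of the mass of $|\phi|^2$ lies there, so \eqref{claim} holds.

\smallskip
\emph{Case 2: $2\le j\le J$.} Let $g=Ph_0\in E_j$. A change of variables gives
$$\int W_\infty(\sqrt2h_0)|g|^2d\xi=\f{p^2\kappa}4\int\bigl|P\bigl(\sqrt{2/p}\;\xi\bigr)\bigr|^2h_0^2\,d\xi .$$
The polynomial $P(\sqrt{2/p}\,\xi)$ equals $(2/p)^{j/2}P(\xi)$ plus terms of lower degree, and these are orthogonal to $P$ for the weight $h_0^2$. So the last expression is at least
$$\f{p^2\kappa}4\Bigl(\f2p\Bigr)^j\|g\|_2^2\ge\kappa\|g\|_2^2 .$$
We are dealing with Hermitian forms on finitely many finite-dimensional spaces. Hence \eqref{claim} follows, first for large $L$ by monotone convergence, and then for large $n$ by Lemma~\ref{modes}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n\ge2$, $\|Y\|_2=1$ and $\delta=\delta(Y)$. The cone $\CS_n$ spans $\HH_n^d$, so a point of $\CS_n$ nearest to $Y$ is nonzero. After a rotation, it is a positive multiple of $e_n$. The difference $Z$ between $Y$ and this point is orthogonal to the tangent space of $\CS_n$, which contains the functions
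$$\Re\bigl(a(x_1-ix_2)^n\bigr),\qquad\Re\bigl((x_1-ix_2)^{n-1}\,b\cdot\xi\bigr),\qquad a\in\CC,\ b\in\CC^m .$$
These are the terms with $j=0$ and $j=1$ in \eqref{expand}. Thus
\begin{equation}\label{near}
Y=\sqrt{1-\delta^2}\,e_n+Z,\qquad\|Z\|_2=\delta,
\end{equation}
where the components $\phi_0$ and $\phi_1$ of $Z$ vanish.

\smallskip
\emph{Case 1: $q=2$.} We show that, for some $c_1>0$ and all large $n$,
\begin{equation}\label{ptwo}
\|Y\|_p\ge(1+c_1\delta^2)\|e_n\|_p .
\end{equation}
Fix $\theta\in(p/2,1)$. If $\delta$ is small and $n$ is large, then \eqref{near} and Proposition~\ref{local} give
$$\|Y\|_p^p\ge(1-\delta^2)^{p/2}(1+\theta\delta^2)\|e_n\|_p^p .$$
This implies \eqref{ptwo} for $\delta\le\delta_0$, where $\delta_0>0$ is independent of $n$. By Proposition~\ref{global},
$$\liminf_{n\to\infty}\ \inf\bigl\{\|Y\|_p^p:\ Y\in\HH_n^d,\ \|Y\|_2=1,\ \delta(Y)\ge\delta_0\bigr\}>\kappa .$$
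Since $\|e_n\|_p^p\to\kappa$, we get \eqref{ptwo} for $\delta\ge\delta_0$ as well, after decreasing $c_1$.

\smallskip
\emph{Case 2: $q>2$.} The norms $\|e_n\|_\infty$ and $\|e_n\|_1$ are bounded by a constant $K$. Let $0<\eta<1/2$ and $\ell=2+\f1m$. If $q$ is close enough to $2$, then $\|e_n\|_q^q\ge1-\eta$ by H\"older's inequality. Also, by Taylor's formula, for all real $a,b$ with $|a|\le K$,
\begin{align*}
|a+b|^q-|a|^q-q|a|^{q-2}ab&\le\tfrac12q(q-1)(K+|b|)^{q-2}b^2\\
&\le(1+\eta)b^2+\eta|b|^\ell .
\end{align*}
Apply this to \eqref{near} and integrate. The linear term vanishes, because the frequencies of $|e_n|^{q-2}e_n$ in $t$ are odd multiples of $n$. By Lemma~\ref{tools}(i),
$$\|Y\|_q^q\le(1-\delta^2)\|e_n\|_q^q+(1+C\eta)\delta^2\le(1+C'\eta\,\delta^2)\|e_n\|_q^q,$$
with $C'$ depending only on $d$. Choose $\eta$ so that $C'\eta\le c_1/2$; this determines $q_0$. Dividing by \eqref{ptwo}, we obtain \eqref{stab} for all $2\le q\le q_0$.
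\end{proof}

\section{Applications}

\subsection{The free Schr\"odinger equation}
By the lens transform, if $\tau=\tan t$ and $|t|<\pi/2$, then
$$\|e^{i\tau\Delta/2}f\|_p=(1+\tau^2)^{\f m2(\f1p-\f12)}\|U_{-t}f\|_p .$$
The norm $\|U_tf\|_p$ has period $\pi$ in $t$. So \eqref{geo} becomes the sharp inequality
$$\exp\int_\RR\log\|e^{i\tau\Delta/2}f\|_{L^p(\RR^m)}\,\f{d\tau}{\pi(1+\tau^2)}\ \ge\ \f{(8\pi/p)^{m/(2p)}}{(4\pi)^{m/4}}\,\|f\|_{L^2(\RR^m)},$$
valid for $0<p<2$ whenever the positive part of the integrand is integrable. Its extremizers are the Gaussians of Theorem~\ref{flat}.

\subsection{An uncertainty principle for R\'enyi entropies}
For a probability density $\rho$ let $\mathsf H_\beta(\rho)=(1-\beta)^{-1}\log\int\rho^\beta$. The uncertainty relation that follows from Beckner's theorem involves two different, conjugate, orders $\beta$ (see \cite{BB}). Theorem~\ref{flat} gives a sharp relation with a single order. If $0<\beta<1$ and $f$ is a Schwartz function with $\|f\|_2=1$, then
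$$\int_\TT\mathsf H_\beta\bigl(|U_tf|^2\bigr)\,dt\ge\mathsf H_\beta(h_0^2)=\f m2\Bigl(\log\pi-\f{\log\beta}{1-\beta}\Bigr).$$
The mean over $\TT$ cannot be replaced by the mean over the angles $2\pi j/k$, for any $k$. Indeed, for $m=1$ the function $h_0+\ve h_{2k}$ is fixed by $U_{2\pi/k}$. Its $L^2$ norm is $1+O(\ve^2)$, while its $L^{2\beta}$ norm has nonzero derivative at $\ve=0$, because $\int H_{2k}(\xi)e^{-\beta\xi^2}d\xi\ne0$.

\subsection{Flux through the nodal set}
Sogge and Zelditch \cite{SZ} proved an identity which, for $Y\in\HH_n^d$ and with the Riemannian measures on both sides, reads
$$2\int_{\{Y=0\}}|\nabla Y|=n(n+d-2)\int_{\sph}|Y| .$$
By Corollary~\ref{cor}, among harmonics of degree $n\ge n_0(d)$ with a given $L^2$ norm, the total flux of the gradient through the nodal set is smallest for the sectoral harmonics, and only for them.

\begin{thebibliography}{99}

\bibitem{Ar} V. V. Arestov, On integral inequalities for trigonometric polynomials and their derivatives, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{45} (1981), 3--22.

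\bibitem{Be} W. Beckner, Inequalities in Fourier analysis, \emph{Ann. of Math.} \textbf{102} (1975), 159--182.

\bibitem{BB} I. Bia{\l}ynicki-Birula, Formulation of the uncertainty relations in terms of the R\'enyi entropies, \emph{Phys. Rev. A} \textbf{74} (2006), 052101.

\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} \textbf{100} (1991), 18--24.

\bibitem{BS} M. D. Blair and C. D. Sogge, On Kakeya--Nikodym averages, $L^p$-norms and lower bounds for nodal sets of eigenfunctions in higher dimensions, \emph{J. Eur. Math. Soc.} \textbf{17} (2015), 2513--2543.

\bibitem{Ca} E. A. Carlen, Some integral identities and inequalities for entire functions and their application to the coherent state transform, \emph{J. Funct. Anal.} \textbf{97} (1991), 231--249.

\bibitem{CCRSW} R. R. Coifman, M. Cwikel, R. Rochberg, Y. Sagher and G. Weiss, A theory of complex interpolation for families of Banach spaces, \emph{Adv. Math.} \textbf{43} (1982), 203--229.

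\bibitem{DFT} F. Dai, H. Feng and S. Tikhonov, Reverse H\"older's inequality for spherical harmonics, \emph{Proc. Amer. Math. Soc.} \textbf{144} (2016), 1041--1051.

\bibitem{DGT} L. De Carli, D. Gorbachev and S. Tikhonov, Pitt and Boas inequalities for Fourier and Hankel transforms, \emph{J. Math. Anal. Appl.} \textbf{408} (2013), 762--774.

\bibitem{DG} L. De Carli and L. Grafakos, On the restriction conjecture, \emph{Michigan Math. J.} \textbf{52} (2004), 163--180.

\bibitem{Duo} J. Duoandikoetxea, Reverse H\"older inequalities for spherical harmonics, \emph{Proc. Amer. Math. Soc.} \textbf{101} (1987), 487--491.

\bibitem{Fo} D. Foschi, Maximizers for the Strichartz inequality, \emph{J. Eur. Math. Soc.} \textbf{9} (2007), 739--774.

\bibitem{Fou} J. J. F. Fournier, Mixed norms and rearrangements: Sobolev's inequality and Littlewood's inequality, \emph{Ann. Mat. Pura Appl.} \textbf{148} (1987), 51--76.

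\bibitem{HZ} D. Hundertmark and V. Zharnitsky, On sharp Strichartz inequalities in low dimensions, \emph{Int. Math. Res. Not.} (2006), Art. ID 34080.

\bibitem{Ja} S. Janson, On hypercontractivity for multipliers on orthogonal polynomials, \emph{Ark. Mat.} \textbf{21} (1983), 97--110.

\bibitem{Li} E. H. Lieb, Integral bounds for radar ambiguity functions and Wigner distributions, \emph{J. Math. Phys.} \textbf{31} (1990), 594--599.

\bibitem{Lu} J.-H. Lu, A note on a theorem of Stanton--Weinstein on the $L^4$-norm of spherical harmonics, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{102} (1987).

\bibitem{So1} C. D. Sogge, Oscillatory integrals and spherical harmonics, \emph{Duke Math. J.} \textbf{53} (1986), 43--65.

\bibitem{So2} C. D. Sogge, Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions, \emph{Tohoku Math. J.} \textbf{63} (2011), 519--538.

\bibitem{SZ} C. D. Sogge and S. Zelditch, Lower bounds on the Hausdorff measure of nodal sets, \emph{Math. Res. Lett.} \textbf{18} (2011), 25--37.

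\bibitem{SW} R. J. Stanton and A. Weinstein, On the $L^4$ norm of spherical harmonics, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{89} (1981), 343--358.

\end{thebibliography}

\end{document}
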